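\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}

\begin{document}
\title{Fixed points of the BRW smoothing transforms without moment or drift conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study nonnegative solutions of $W\overset d=\sum_{i=1}^LX_iW_i$, where $L$ may be infinite. With no moment assumption, every solution is shown to be a mixture of sums of (semi)stable laws, directed by an endogenous random measure on the indices. Iksanov's criterion for elementary fixed points is then extended from associated random walks that drift to infinity to all oscillating ones. The new criterion is necessary and sufficient, and it is again the convergence of a perpetuity. As a by-product we decide when a moment condition of Boutaud and Maillard is optimal. Finally, we show that the classical description of fixed points fails in general. Although a characteristic exponent exists, there may be no fixed point, two non-proportional fixed points of the same index, or fixed points of a continuum of indices.
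\end{abstract}

\section{Introduction}

Let $X=(X_i)_{i\ge1}$ be a random sequence of nonnegative numbers, with $X_i>0$ exactly for $i\le L$, where $0\le L\le\infty$. The \emph{branching random walk (BRW) smoothing transform} sends the common law of independent nonnegative variables $W_i$, independent of $X$, to the law of $\sum_iX_iW_i$. A \emph{fixed point} is a law on $[0,\infty)$, other than $\delta_0$, whose Laplace--Stieltjes transform (LST) satisfies
\[
\varphi(s)=\E\prod_{i=1}^L\varphi(sX_i),\qquad s\ge0 .
\]
Let $\chi$ be the intensity measure of $\{X_i\}_{i\le L}$, let $m(\theta)=\int x^\theta\chi(dx)$, and let $G$ be the closed subgroup of $(0,\infty)$ generated by the support of $\chi$. We exclude trivial cases by assuming $\Pp(L\ge2)>0$ and $G\neq\{1\}$.

Attach independent copies $X(v)$ of $X$ to the vertices $v\in\bigcup_{n\ge0}\mathbb N^n$. Put $\Pi(\varnothing)=1$ and $\Pi(vi)=\Pi(v)X_i(v)$, and ignore vertices with $\Pi(v)=0$. Let $\F_n=\sigma(X(v):|v|<n)$. If $Y$ is a function of the weighted tree, $[Y]_v$ is the same function of the subtree rooted at $v$. A finite function $Y\ge0$ with $Y=\sum_iX_i^\theta[Y]_i$ almost surely (a.s.) is an \emph{endogenous solution of index $\theta$}.

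Suppose that $m(\alpha)=1$ for some $\alpha\in(0,1]$. The BRW has positions $V(v)=-\alpha\log\Pi(v)$. Let $(X^{(j)},I_j)$, $j\ge1$, be independent \emph{marks} with
\[
\E f(X^{(j)},I_j)=\E\sum_iX_i^\alpha f(X,i).
\]
Write $V_i^{(j)}=-\alpha\log X_i^{(j)}$. The \emph{associated random walk} is $S_n=\sum_{j\le n}V^{(j)}_{I_j}$. As in Iksanov (2004), we use

\medskip\noindent\textbf{Condition D$_\alpha$:} $m(\alpha)=1$ and $\limsup_nS_n=+\infty$ a.s.\medskip

\noindent It implies $m(\theta)>1$ for $0\le\theta<\alpha$, since otherwise $e^{(1-\theta/\alpha)S_n}$ would be a supermartingale.

A fixed point is \emph{$\alpha$-elementary} if $1-\varphi(s)\sim cs^\alpha$ as $s\to0$. Iksanov (2004, Theorem 2) characterized the existence of such fixed points; see also Alsmeyer and Iksanov (2009). They require $S_n\to+\infty$. For oscillating walks, an exact criterion for their analogue is known when the variance is finite (A\"id\'ekon (2013), Chen (2015)). Sufficient conditions are known for walks attracted to stable laws (He, Liu and Zhang (2018), Boutaud and Maillard (2020)).

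All fixed points were described by Alsmeyer, Biggins and Meiners (2012). They assume that a solution exists and that either $m(\theta)<\infty$ for some $\theta<\alpha$, or $0<\E S_1<\infty$ and an $x\log x$ condition holds. Alsmeyer and Mallein (2019) added the centred case with finite variance under the A\"id\'ekon--Chen condition. These results suggest the following statement.
\begin{quote}
$(\star)$ Under Condition D$_\alpha$ alone a fixed point exists, and all fixed points are (semi)stable mixtures over a single endogenous solution of index $\alpha$.
\end{quote}
We extend Iksanov's criterion to every walk satisfying D$_\alpha$. We also disprove $(\star)$ in three ways and prove a representation that holds in its place for all weights.

The results are stated in Section 2 and proved in Section 3. Section 4 treats the problem of Boutaud and Maillard, Section 5 contains comments, and three lemmas are proved in the Appendix. The following notation is used under D$_\alpha$.

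\noindent(a) $\sigma=\inf\{n\ge1:S_n\ge0\}$ and $H=S_\sigma$. The partial sums of independent copies of $H$ are $0=H_0,H_1,\dots$. Their renewal measure is $U$, and $U(x)=U([0,x])$.

\noindent(b) $R(x)=\sum_{n\ge0}\Pp(S_n\ge-x,\ S_n<S_k\text{ for all }k<n)$ for $x\ge0$, and $R(x)=1$ for $x<0$. Both $U$ and $R$ are finite, nondecreasing and subadditive on $[0,\infty)$. Hence $R(x+a)/R(x)\to1$ as $x\to\infty$.

\noindent(c) $\Psi(x)=e^{-x}R(x)$. By subadditivity,
\begin{equation}\label{psi}
e^{-h}\Psi(x)\le\Psi(h+x)\le2\Psi(h)\Psi(x),\qquad h\ge0,\ x\in\mathbb R .
\end{equation}

\section{Results}
\subsection{Arbitrary fixed points}

Let $\cE$ be the set of Bernstein functions $\rho$ such that $\rho(0+)=0$, $\rho(1)=1$ and $\rho(gt)=\rho(g)\rho(t)$ for $g\in G$, $t>0$. Each has an index $\theta=\theta(\rho)\in(0,1]$ with $\rho(g)=g^\theta$ on $G$. Let $\cE_\theta$ consist of those with index $\theta$. If $G=(0,\infty)$ or $\theta=1$, then $\cE_\theta=\{t^\theta\}$. In the remaining cases $\cE_\theta$ also contains semistable exponents.

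The first theorem needs neither Condition D$_\alpha$ nor the finiteness of $m$ at any point.

\begin{theorem}\label{T1}
The LSTs of the fixed points are exactly the functions
\begin{equation}\label{rep}
\varphi(s)=\E\exp\Big(-\int_{\cE}\rho(s)\,Z(d\rho)\Big),
\end{equation}
where $Z$ is a finite random measure on $\cE$, not a.s. zero, which is a function of the weighted tree and satisfies
\begin{equation}\label{Zeq}
Z(d\rho)=\sum_iX_i^{\theta(\rho)}[Z]_i(d\rho)\quad\text{a.s.}
\end{equation}
The integral in \eqref{rep} is a.s. determined by $\varphi$, and $Z$ is carried by $\{\rho:m(\theta(\rho))\le1\}$.
\end{theorem}

In particular, if $m(\theta)>1$ for all $\theta<1$, then every fixed point is the law of an endogenous solution of index $1$.

\subsection{Existence and uniqueness}

Assume D$_\alpha$. Borrowing a term from Alsmeyer and Mallein (2019), we call a fixed point \emph{tame} if
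\[
1-\varphi(s)=O\big(s^\alpha R(-\alpha\log s)\big),\qquad s\to0 .
\]
By Lemma \ref{L2}, the limit $D=\lim_n\sum_{|v|=n}\Psi(V(v))$ exists a.s. and is an endogenous solution of index $\alpha$, possibly zero. Put
\[
B=\sum_{j=1}^{\sigma}\sum_i\Psi\big(S_\sigma-S_j+V^{(j)}_i\big).
\]

\begin{theorem}\label{T2}
Under Condition D$_\alpha$ the following are equivalent:
\begin{itemize}
\item[(i)] a tame fixed point exists;
\item[(ii)] $\Pp(D>0)>0$;
\item[(iii)] $\E\,U(\log^+B)<\infty$.
\end{itemize}
\end{theorem}

If $S_n\to\infty$, then $R$ is bounded and $D$ is a multiple of the limit of Biggins' martingale. Thus (i) holds exactly when an $\alpha$-elementary fixed point exists, and we are in the situation of Iksanov's theorem. If $S_n$ is centred with finite variance, $D$ is a multiple of the limit of the derivative martingale. Since $U(x)\asymp x/\E(H\wedge x)$, condition (iii) has the form of the integral test of Goldie and Maller (2000).

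The idea of the proof is as follows. After a change of measure, the spine of the BRW is conditioned to stay nonnegative, so its steps are dependent. It can, however, be cut into independent time-reversed ladder excursions. The mass born along the spine then becomes comparable to a perpetuity driven by $(H,B)$.

For most walks (iii) can be read from one generation. For $y\ge0$ put
\[
\Gamma(y)=\sum_{i:\,y+V(i)\ge0}\Psi(y+V(i)).
\]

\begin{proposition}\label{P3}
Under D$_\alpha$, the condition
\begin{equation}\label{M}
\int_{[0,\infty)}e^y\,\E\big[\Gamma(y)\wedge\Gamma(y)^2\big]\,U(dy)<\infty
\end{equation}
implies (iii). Suppose that $R$ is bounded, or that $\liminf_{x\to\infty}U(Kx)/U(x)>1$ for some $K>1$. Then (iii) implies \eqref{M}, and also
\[
1-\E e^{-s^\alpha D}\asymp s^\alpha R(-\alpha\log s),\qquad s\to0 .
\]
\end{proposition}

The assumption on $U$ holds when $\E H<\infty$ and when $H$ is attracted to a stable law.

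\begin{theorem}\label{T4}
Assume D$_\alpha$ and (iii).

(a) Every endogenous solution of index $\alpha$ is a constant multiple of $D$. The tame fixed points are those with LST $\E e^{-c\rho(s)D}$, where $c>0$ and $\rho\in\cE_\alpha$.

(b) If $\alpha=1$ or $\E H<\infty$, there are no other fixed points.
\end{theorem}

\subsection{Counterexamples}

\begin{theorem}\label{T5}
(a) There are weights $X_i\le1/2$, with D$_1$ and $\E S_1<\infty$, that have no fixed point.

(b) There are weights $X_i\le1/2$, with $L<\infty$, D$_1$ and $\E S_1<\infty$, that have two fixed points which are not rescalings of each other.

(c) There is an integer random variable $N\ge2$ with the following property. For every $\alpha\in(0,1)$, the weights $X_1=\dots=X_N=N^{-1/\alpha}$, $L=N$, have a nonzero endogenous solution $Y_\theta$ of every index $\theta\in[\alpha,1]$.
\end{theorem}

In (c) we have $D=1$, and the positive $\alpha$-stable law is an elementary fixed point. Yet $\E\exp(-s^\theta Y_\theta)$ gives a further fixed point for each $\theta\in(\alpha,1]$. By Theorem \ref{T1}, no two of these are rescalings of each other. So every index allowed by Theorem \ref{T1} can occur, and the extra assumption in Theorem \ref{T4}(b) cannot be dropped. Part (b) shows that (iii) cannot be dropped for uniqueness even when $\alpha=1$.

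\section{Proofs of the results}

For a ray $\xi\in\mathbb N^{\mathbb N}$, its vertex in generation $n$ is $\xi_n$. The set of rays through $v$ is $C(v)$.

\begin{proof}[\textbf{Proof of Theorem \ref{T1}}]
If $Z$ satisfies \eqref{Zeq}, then $W(t)=\int\rho(t)Z(d\rho)$ is a Bernstein function with $W(0+)=0$ and
\begin{equation}\label{Weq}
W(t)=\sum_i[W]_i(tX_i).
\end{equation}
So \eqref{rep} is the LST of a fixed point. Also $\E(e^{-W(t)}|\F_n)=\prod_{|v|=n}\varphi(t\Pi(v))$, which shows that $\varphi$ determines $W$. The values of $W$ on $G$ in turn determine the image of $Z$ under $\theta(\cdot)$.

Conversely, let $\varphi$ be the LST of a fixed point. The function $\psi=-\log\varphi$ is concave, nondecreasing and positive on $(0,\infty)$.

\emph{Step 1: measures on the rays.} Put $W_n(t)=\sum_{|v|=n}\psi(t\Pi(v))$. Then $e^{-W_n(t)}$ is a bounded martingale, and
\[
(1\wedge s)W_n(t)\le W_n(st)\le(1\vee s)W_n(t).
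\]
Hence a.s. $W_n(t)\to W(t)$ for all $t$, and $\E e^{-W(t)}=\varphi(t)$. As $\varphi(0+)=1$, we get $W(0+)=0$, so $W$ is finite. Fatou's lemma gives ``$\ge$'' in \eqref{Weq}. Equality follows because both sides have the same mean after applying $x\mapsto e^{-x}$.

Thus $\nu_t(C(v))=[W]_v(t\Pi(v))$ defines finite measures on the rays. Put $\nu=\nu_1$. We have $\nu_t\le(1\vee t)\nu$. By martingale convergence $\nu_t(d\xi)=\rho_\xi(t)\nu(d\xi)$, where
\[
\rho_\xi(t)=\lim_n\nu_t(C(\xi_n))/\nu(C(\xi_n))\quad\text{for $\nu$-a.e. }\xi .
\]
Let $\mathcal K$ be the set of nonnegative concave nondecreasing functions on $(0,\infty)$ that equal $1$ at $1$. It is compact under locally uniform convergence; let $d$ be a metric for this topology. Then $\rho_\xi\in\mathcal K$, and $\rho_\xi(0+)=0$ for $\nu$-a.e. $\xi$.

\emph{Step 2: $\sup_{|v|=n}\Pi(v)\to0$ a.s.} Fix $\varepsilon>0$. There are $\delta,p>0$ such that, with probability $p$, at least two of the variables $[W]_i(\varepsilon X_i)$ exceed $\delta$. Let $E_n$ be the event that some vertex of generation at least $n$ has two children whose sets of rays both have $\nu$-mass above $\delta$. As $\nu$ is finite, $E_n$ decreases to a null event. So $\Pp(E_n|\F_n)\to0$ a.s. But $\Pp(E_n|\F_n)\ge p$ whenever $\sup_{|v|=n}\Pi(v)>\varepsilon$.

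\emph{Step 3: a law of large numbers.} If the variables $c_n(v)$ are $\F_n$-measurable and uniformly bounded, then
\begin{equation}\label{lln}
\int c_n(\xi_n)\,\nu_t(d\xi)-\sum_{|v|=n}c_n(v)\psi(t\Pi(v))\to0\quad\text{in probability.}
\end{equation}
By uniform approximation it suffices to treat $c_n\in\{0,1\}$. Call the two terms $T_n$ and $t_n$. Given $\F_n$, the variables $T_n$ and $W(t)-T_n$ are independent, and $\E(e^{-T_n}|\F_n)=e^{-t_n}$. For independent $A,A'$ one has $\operatorname{Var}(AA')\ge(\E A')^2\operatorname{Var}A$. Therefore
\[
\E\big[e^{-2W_n(t)}(e^{-T_n}-e^{-t_n})^2\big]\le\E\big(e^{-W(t)}-e^{-W_n(t)}\big)^2\to0 .
\]
Since $T_n\le W(t)$ and $t_n\le W_n(t)$, \eqref{lln} follows.

\emph{Step 4: identification of $\rho_\xi$.} Define $\Lambda_v\in\mathcal K$ by $\Lambda_v(t)=\psi(t\Pi(v))/\psi(\Pi(v))$. Apply \eqref{lln} to the pairs $(t,c_n)$ and $(1,c_n\Lambda_v(t))$. This gives
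\[
\int c_n(\xi_n)\big(\rho_\xi(t)-\Lambda_{\xi_n}(t)\big)\nu(d\xi)\to0\quad\text{in probability.}
\]
Let $g_n(\xi_n)$ be the conditional expectation of $\rho_\xi(t)$ given $\F_n$ and $\xi_n$, under the finite measure $e^{-W(1)}\Pp(d\omega)\nu(d\xi)$. Then $\int|g_n(\xi_n)-\rho_\xi(t)|\nu(d\xi)\to0$ in probability. Choosing $c_n(v)=\operatorname{sign}(g_n(v)-\Lambda_v(t))$ yields
\[
\int|\rho_\xi(t)-\Lambda_{\xi_n}(t)|\,\nu(d\xi)\to0\quad\text{in probability.}
\]
This holds for every $t$, so
\begin{equation}\label{conv}
\int d(\Lambda_{\xi_n},\rho_\xi)\,\nu(d\xi)\to0\quad\text{in probability.}
\end{equation}
By Step 2 and $\psi(s)\sim1-\varphi(s)$, almost every $\rho_\xi$ is a limit of functions $(1-\varphi(tx))/(1-\varphi(x))$. It is therefore a Bernstein function.

\emph{Step 5: one more generation.} Put $\rho^x(t)=\rho(xt)/\rho(x)$, so that $\Lambda_{vi}=\Lambda_v^{X_i(v)}$. Let $f\ge0$ be continuous on $\mathcal K^2$. By \eqref{lln} in generation $n+1$ and by \eqref{conv},
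\[
\sum_{|v|=n}\psi(\Pi(v))\sum_i\Lambda_v(X_i(v))\,f\big(\Lambda_v,\Lambda_v^{X_i(v)}\big)\to\int f(\rho_\xi,\rho_\xi)\,\nu(d\xi)
\]
in probability. Keep only the terms with $i\le K$ and $1/K\le X_i(v)\le K$. The truncated sum has conditional variance, given $\F_n$, at most $C\,W_n(1)\sup_{|v|=n}\psi(\Pi(v))$, which tends to $0$. Its conditional mean is $\sum_v\psi(\Pi(v))F_K(\Lambda_v)$, where the function
\[
F_K(\rho)=\E\sum_{i\le K}1_{\{1/K\le X_i\le K\}}\rho(X_i)f(\rho,\rho^{X_i})
\]
is continuous. This mean tends to $\int F_K(\rho_\xi)\nu(d\xi)$. Let $Z$ be the image of $\nu$ under $\xi\mapsto\rho_\xi$. Letting $K\to\infty$, we obtain a.s.
\[
\iint\rho(x)f(\rho,\rho^x)\,\chi(dx)Z(d\rho)\le\int f(\rho,\rho)\,Z(d\rho).
\]

Take $f=d$. For $Z$-a.e. $\rho$, the closed group $\{x:\rho^x=\rho\}$ carries $\chi$ and so contains $G$. Thus $\rho\in\cE$. Next let $f$ depend only on its first argument and run through a countable dense set. This gives $m(\theta(\rho))=\int\rho\,d\chi\le1$ for $Z$-a.e. $\rho$.

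Finally, $W(t)=\int\rho(t)Z(d\rho)$. On $C(i)$ the measure $\nu_t$ is $[\nu_{tX_i}]_i$. Its density with respect to $[\nu]_i$ is $\rho(tX_i)=X_i^{\theta(\rho)}\rho(t)$, where $\rho$ is computed in the subtree of $i$. This proves \eqref{Zeq}.
\end{proof}

The next three proofs use the Appendix. A vertex is \emph{admissible} if $V\ge0$ at the vertex and at all its ancestors. We write
\[
D_n^+=\sum_{|v|=n,\ v\text{ admissible}}\Psi(V(v)),\qquad \ell(x)=e^x\,\E\big(1-e^{-e^{-x}D}\big).
\]
The process $D^+_n$ is a martingale, with limit $D^+$, and $\ell$ is nondecreasing. The Appendix constructs a law $\Q$ of a tree with a spine $\xi$, whose restriction to $\F_n$ has density $D_n^+$. Let $\Xi$ be the sum of $\Psi(V(u))$ over all children $u$ of spine vertices.

\begin{proof}[\textbf{Proof of Theorem \ref{T2}}]
(ii)$\Rightarrow$(i). By Theorem \ref{T1}, $\E e^{-s^\alpha D}$ is the LST of a fixed point. It is tame because $\ell\le2R$ (Lemma \ref{L2}).

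(i)$\Rightarrow$(ii). For a tame fixed point, Steps 1 and 2 above give, with $C$ independent of $t$,
\begin{equation}\label{tame}
W(t)\le Ct^\alpha D,\qquad t>0 .
\end{equation}
Since $W$ is not a.s. zero, neither is $D$.

(iii)$\Rightarrow$(ii). By Lemma \ref{L3}, $\Xi<\infty$ $\Q$-a.s. By Lemma \ref{L1}(d), the $\Q$-expectation of $D_n^+$ given the spine marks is at most $\Xi$ for $n\ge1$. Hence
\[
\E[D_n^+;D_n^+>M]=\Q(D_n^+>M)\le\E_\Q(1\wedge\Xi/M).
\]
So $D_n^+$ is uniformly integrable and $\E D\ge\E D^+=1$.

(ii)$\Rightarrow$(iii). By Lemma \ref{L2}, $\E D^+=1$. So the tree marginal of $\Q$ is absolutely continuous with respect to $\Pp$. For admissible $v$ let
\[
D^+(v)=\lim_n\sum\{\Psi(V(u)):|u|=n,\ u\text{ an admissible descendant of }v\}.
\]
The convergence holds a.s. and in mean, and $D^+(v)\le D\wedge e^{-V(v)}[D]_v$. By Lemma \ref{L1}(c), $\Q(A,\xi_{|v|}=v)=\E[D^+(v);A]$ for every event $A$ of the tree, where $D^+(v)=0$ if $v$ is not admissible.

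The function $g(y)=(1-e^{-y})/y$ is decreasing. With $x=V(\xi_n)$ we therefore have
\[
\frac{\ell(x)}{R(x)}\ge\E_\Q\big[g(D^+(\xi_n))\,\big|\,\F_n,\xi_n\big]\ge\E_\Q[g(D)\,|\,\F_n,\xi_n]\to g(D)>0 .
\]
Put $\mathcal B_\delta=\{x\ge0:\ell(x)<\delta R(x)\}$. As $\ell>0$, it follows that
\begin{equation}\label{bad}
\Q(\text{the spine visits }\mathcal B_\delta)\to0\quad\text{as }\delta\to0 .
\end{equation}
Fix $\delta$ for which this probability is below $1$. We show that $\Xi<\infty$ a.s. on the event that the spine avoids $\mathcal B_\delta$. There are four kinds of terms.
\begin{itemize}
\item The spine vertices contribute a sum with mean at most $\int\Psi R\,dU<\infty$, by Lemma \ref{L1}(c).
\item Only finitely many vertices have $V<0$, by Lemma \ref{L2}.
\item Given $\F_{n+1}$ and $\xi_n$, the vertex $\xi_{n+1}$ is chosen among the admissible children of $\xi_n$ in proportion to $\Psi$. The normalizing sum is at most $\sup_kD_k^+<\infty$. By L\'evy's conditional Borel--Cantelli lemma, the children located in $\mathcal B_\delta$ contribute a finite sum on our event.
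\item For children $u$ off the spine, the $[D]_u$ are independent copies of $D$ given the spine marks, and $\sum_ue^{-V(u)}[D]_u\le D<\infty$. The three-series theorem gives $\sum_ue^{-V(u)}\ell(V(u))<\infty$. This bounds the remaining terms, since $R\le\ell/\delta$ on $[0,\infty)\setminus\mathcal B_\delta$.
\end{itemize}
Hence $\Q(\Xi<\infty)>0$, and Lemma \ref{L3} gives (iii).
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{P3}}]
By Lemma \ref{L1}(c), the integral in \eqref{M} equals $\E_\Q\sum_n(1\wedge\Gamma_n)$, where $\Gamma_n$ is the sum of $\Psi$ over the admissible children of $\xi_n$. So \eqref{M} implies $\sum_n\Gamma_n<\infty$ a.s. Only these children matter in the proof of (iii)$\Rightarrow$(ii). Thus (ii), and with it (iii), holds.

Conversely, assume (iii). We claim that $\ell\ge\delta'R$ on $[0,\infty)$ for some $\delta'>0$. This is clear if $R$ is bounded. Otherwise, for large $x$,
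\[
\Q\big(H_k\in(x,Kx]\text{ for some }k\big)\ge1-U(x)/U(Kx)\ge c>0 .
\]
Choose $\delta$ so that the probability in \eqref{bad} is below $c$. The spine visits every $H_k$, so $(x,Kx]$ contains a point outside $\mathcal B_\delta$. Hence $\ell(Kx)\ge\delta R(x)\ge\delta R(Kx)/\lceil K\rceil$. This proves the claim and the asserted two-sided estimate.

Put $u_i=e^{-y-V(i)}\ell(y+V(i))\in[0,1]$. The equation for $D$ gives
\[
k(y):=\E\ell(y+S_1)-\ell(y)=e^y\,\E\Big[\sum_iu_i-1+\prod_i(1-u_i)\Big]\ge0 .
\]
Sum this along the walk until it enters $(-\infty,0)$. Since $\ell\le2R$, Lemma \ref{L1}(a,d) gives $\int k\,dU<\infty$.

The expression in brackets is nondecreasing in each $u_i$, so we may drop the indices with $y+V(i)<0$. Let $s\ge\delta'\Gamma(y)$ be the sum of the remaining $u_i$. The expression is then at least
\[
s-1+e^{-s}-\tfrac12\sum u_i^2\ \ge\ \tfrac13(s\wedge s^2)-2\sum\Psi(y+V(i))^2 .
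\]
This yields \eqref{M}, because Lemma \ref{L1}(a) gives
\begin{equation}\label{diag}
\int e^y\,\E\sum_{i:\,y+V(i)\ge0}\Psi(y+V(i))^2\,U(dy)\le\int\Psi R\,dU<\infty .\qedhere
\end{equation}
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T4}}]
(a) Let $Y$ be a nonzero endogenous solution of index $\alpha$. Give $C(v)$ the mass $e^{-V(v)}[Y]_v$, and let $Y^+$ be the mass of the rays on which $V\ge0$. On every ray $V\to\infty$. Split the rays at their first minimum, either overall or from generation $n$ on. In the notation of the Appendix,
\begin{equation}\label{split}
Y=\sum_{w\text{ ladder}}e^{-V(w)}[Y^+]_w,\qquad Y^+=\sum_{w\in\cL_n}e^{-V(w)}[Y^+]_w .
\end{equation}
If $c=\E Y^+<\infty$, then $\E(Y^+|\F_n)=cD_n^+$. Hence $Y^+=cD^+$ and $Y=cD$.

It remains to bound $c_K=\E F$, where $F=Y^+\wedge K$. Put
\[
T_n=c_K^{-1}\sum_{w\in\cL_n}e^{-V(w)}[F]_w\le Y/c_K .
\]
By Lemma \ref{L1}(b), the law $T_n\cdot\Pp$ arises as follows. Follow $\Q$ up to the first block end $\tau\ge n$. Attach a tree with law $(F/c_K)\cdot\Pp$ to $\xi_\tau$, and ordinary trees to the children off the spine. Under this law, $T_n$ has three parts.
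\begin{itemize}
\item The terms from the ordinary trees have conditional mean at most $\Xi$.
\item The terms $w=\xi_k$, $n\le k<\tau$, sum to at most $(K/c_K)\sum_{k\ge n}e^{-V(\xi_k)}$.
\item The terms from the subtree of $\xi_\tau$ sum to at most $e^{-V(\xi_\tau)}[Y]_{\xi_\tau}/c_K$.
\end{itemize}
The last two parts tend to $0$ in probability as $n\to\infty$. Choose $M$, independent of $K$, with $\E_\Q(1\wedge2\Xi/M)\le1/2$. For large $n$,
\[
\tfrac13\le\E[T_n;T_n\le M]\le\tfrac16+M\,\Pp(T_n>\tfrac16).
\]
So $\Pp(Y>c_K/6)\ge1/(6M)$ for all $K$. As $Y$ is finite, $c_K$ is bounded.

For any fixed point, $Z$ is carried by $\{\theta\ge\alpha\}$. For a tame one, let $t\to\infty$ along $G$ in \eqref{tame}. This shows that $Z$ is carried by $\cE_\alpha$. Each $W(t)$ is then an endogenous solution of index $\alpha$. Hence $W(t)=c\rho(t)D$, and $\rho=W/W(1)\in\cE_\alpha$. Conversely, these fixed points are tame because $\rho(s)=O(s^\alpha)$.

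(b) If $\alpha=1$, then $Z$ is carried by $\cE_1$ and the preceding argument applies. Now let $\E H<\infty$. The overshoots of $(H_k)$ are tight. So there is $a>0$ such that, for every $x\ge0$, the spine visits $[x,x+a]$ with $\Q$-probability at least $1/2$.

Let $\mathcal C_x$ be the set of admissible vertices that are the first on their ancestral line to lie in $[x,x+a]$. Put $A_x=\sum_{v\in\mathcal C_x}\Psi(V(v))$. Then $\E A_x\ge1/2$. Given the weights outside the subtrees rooted in $\mathcal C_x$, the conditional mean of $\sum_{\mathcal C_x}D^+(v)\le D^+$ is $A_x$. So the family $(A_x)$ is uniformly integrable, and $\Pp(A_x>1/4)\ge c>0$ for all $x$.

On the event $\{A_x>1/4\}$ we have $\#\mathcal C_x\ge e^x/(4R(x+a))$. Take any fixed point, and fix $t$ with $1-\varphi(t)<c/2$. Since $W(t)\ge\sum_{\mathcal C_x}[W]_v(t\Pi(v))$,
\[
\frac c2>1-\varphi(t)\ge c\Big(1-\exp\Big(-\frac{e^x\,\psi(te^{-(x+a)/\alpha})}{4R(x+a)}\Big)\Big).
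\]
The fraction is thus bounded in $x$, so the fixed point is tame.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T5}(a)}]
For each $k\ge10$, let there always be $\lfloor2^kk^{-3}\rfloor$ children of weight $2^{-k}$. Their total weight $a_k$ lies in $[k^{-3}/2,k^{-3}]$. Put $a=\sum a_k<1$. Let $b_k=ck^{-3/2}$, $k\ge1$, with $\sum b_k=1-a$. On disjoint events of probabilities $2^{1-k}b_k$, add $2^k$ children of weight $1/2$. Then D$_1$ holds and $\E S_1<\infty$.

Suppose a fixed point exists. The sequence $\lambda(n)=2^n(1-\varphi(2^{-n}))$ is positive and nondecreasing. As $\varphi(1)>0$, the permanent children force $\sum k^{-3}\lambda(k)<\infty$. Hence $\lambda(n)=o(n^2)$.

Put $\varepsilon_n=\sum_{k>n}b_k\asymp n^{-1/2}$. We use $1-\prod(1-u_i)\le\sum u_i$, except that for the added families with $k>n$ we use the bound $1$. This gives
\begin{equation}\label{ne}
\lambda(n)\le\sum_ka_k\lambda(n+k)+(1-a-\varepsilon_n)\lambda(n+1)+2b_n .
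\end{equation}
Call $n$ a \emph{$q$-record} if $\lambda(j)/j^q\le\lambda(n)/n^q$ for all $j\ge n$. If $\lambda(n)=o(n^q)$, then every $j$ has a $q$-record $n\ge j$ with $\lambda(j)/j^q\le\lambda(n)/n^q$.

Let $n$ be a $2$-record. The terms $k\le n$ in \eqref{ne} sum to at most $(a+C/n)\lambda(n)$. The others sum to at most $8\sum_{j>2n}j^{-3}\lambda(j)=o(1)$. Thus $(\varepsilon_n-C'/n)\lambda(n)\le o(1)$, and $\lambda(n)\le\sqrt n$ at all large $2$-records. It follows that $\lambda(j)\le\sqrt j$ for all large $j$.

So there are arbitrarily large $1$-records. At these, \eqref{ne} gives $(\varepsilon_n-C'/n)\lambda(n)\le2b_n$, that is, $\lambda(n)=O(1/n)$. This is impossible.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T5}(b,c)}]
\emph{A common construction.} Let $d\in\{1,2\}$, and let $N_k$ be rapidly increasing integers. Let $p_k$ be nonincreasing, with $p_{k+d}=8/N_k$. A vertex has at most one family of children, of one of two kinds.
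\begin{itemize}
\item Type $k$, with probability $p_k$: $N_k$ children of weight $t_k\le1/2$.
\item Type $k^*$, with probability $p_{k+d}$: $N_k^*$ children of weight $1/2$. These types are used only in (b).
\end{itemize}
Both types have \emph{rank} $k$. Their mean total weights are $a_k=p_kN_kt_k$ and $b_k=p_{k+d}N_k^*/2$, with $b_k=0$ in (c). We shall have $\varepsilon_j:=1-\sum_{k\le j}(a_k+b_k)\in(0,1)$.

The \emph{state} $s(v)$ is the largest rank of a family through which $v$ descends, with $s(\varnothing)=1$. The family of $v$ is \emph{legal} if it has type $k\le s(v)+d$, or type $k^*$ with $k\le s(v)$. Let $h$ be a positive solution of
\begin{equation}\label{h}
h_1=1,\qquad\varepsilon_jh_j=\sum_{k=j+1}^{j+d}a_kh_k,\quad j\ge1 .
\end{equation}
Put $K_n=\sum_{|v|=n}\Pi(v)h_{s(v)}$. Let $\Delta_n$ be the part of $K_n$ from vertices whose parent's family is illegal. Let $J_n$ be the part from vertices that descend through legal families only. By \eqref{h}, $J_n$ is a martingale and
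\[
\E(K_{n+1}-\Delta_{n+1}|\F_n)=K_n=(K_n-\Delta_n)+\Delta_n .
\]
We shall arrange that $\sum\Delta_n<\infty$ a.s. The Robbins--Siegmund theorem says that a nonnegative adapted sequence with $\E(A_{n+1}|\F_n)\le A_n+\Delta_n$ has a finite limit a.s. on $\{\sum\Delta_n<\infty\}$. So $K_n$ converges to a finite limit $Y=Y(h)$.

The vertices of generation $n$ in states at most $j$ have mean total weight $(1-\varepsilon_j)^n$. Hence $Y$ does not change if the root is given another state. As families are finite, $Y$ is an endogenous solution of index $1$.

\emph{$Y$ is not zero.} Let $G_j$ be the mean of $\sum\Pi(v)^2$ over the legally descending vertices in state $j$. Put $\gamma_j=G_jh_j^2/p_{j+d}$. By \eqref{h}, the contribution of the children of such a vertex to $J$ has conditional second moment at most $\Pi(v)^2h_j^2/p_{j+d}$. So $\sum_n\E(J_{n+1}-J_n)^2\le\sum_j\gamma_j$.

All weights are at most $1/2$. Therefore $G_1\le2$, and for $j\ge2$
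\[
G_j\le2a_jt_j\sum_iG_i,\qquad\text{where }\max(1,j-d)\le i<j .
\]
For these $i$ we have $a_jh_j\le h_i$ and $p_{i+d}\le p_j$. Also $a_jt_j=a_j^2/(p_jN_j)$ and $N_jp_{j+d}=8$. This gives $\gamma_j\le\frac14\sum_i\gamma_i$, so $\sum\gamma_j<\infty$. Thus $J_n$ is bounded in $L^2$, and $Y\ge J_\infty$, which has mean $1$.

\emph{Illegal families.} Let $m_j(r)$ be the contribution to $m(r)$ of ranks at most $j$. If $m_j(r)<1$, then $\E\sum_{s(v)\le j}\Pi(v)^r=1/(1-m_j(r))$. Truncate at $1$ the contribution of each illegal family to $\sum\Delta_n$, and use $1\wedge x\le x^r$ for $0<r<1$. The illegal families of types $k$ and $k^*$ then have mean totals at most
\begin{equation}\label{ill}
\frac{p_k(a_kh_k/p_k)^r}{1-m_{k-d-1}(r)}\qquad\text{and}\qquad\frac{p_{k+d}(b_kh_k/p_{k+d})^r}{1-m_{k-1}(r)},
\end{equation}
respectively. Here $r$ may depend on $k$. It suffices to make these bounds summable.

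\emph{Part (c).} Take $d=1$, $N_1=32$ and $p_1=1-\sum_{k\ge2}p_k\ge1/2$. Let $\Pp(N=N_k)=p_k$. For $\theta=\alpha$ take $Y_\alpha=1$. For $\theta>\alpha$, apply the construction to the $\theta$-th powers of the weights, that is, to $t_k=N_k^{-\beta}$ with $\beta=\theta/\alpha>1$.

Choose $\eta_j\in(0,1)$, depending only on $N_j$, with $N_j^{\eta_j}\le1+p_{j+1}/2$. For $k\ge3$ put $r=(1-\eta_{k-2})/\beta$. Then
\[
m_{k-2}(r)\le(1-p_{k-1})(1+p_{k-1}/2)\le1-p_{k-1}/2 .
\]
Moreover
\[
a_kh_k/p_k\le h_{k-1}/p_k\le(a_2\cdots a_{k-1}p_k)^{-1}\le(N_1\cdots N_{k-1})^\beta .
\]
So the first bound in \eqref{ill} is at most $2(N_1\cdots N_{k-2})N_{k-2}N_{k-1}^{-\eta_{k-2}}$. This does not involve $\beta$, and it is below $2^{-k}$ if $N_{k-1}$ is chosen large enough.

\emph{Part (b).} Take $d=2$, $p_1=p_2=1/8$ and $N_k=2^{n_k}$, where the $n_k$ are rapidly increasing powers of $2$. Put $a_k=n_k^{-2}$ and $b_k=2^{-k}-a_k$. These choices determine $t_k\le1/2$ and the integers $N_k^*=b_kN_k/4$. Then $\varepsilon_j=2^{-j}$ and $m(1)=1$. Also $\E S_1<\infty$, because $1/t_k\le N_k^2$.

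Every positive solution of \eqref{h} satisfies $a_{k+2}h_{k+2}\le h_k\le(n_1\cdots n_k)^2$. Given $N_1,\dots,N_{k-1}$, choose $r<1$ with $m_{k-1}(r)<1$. The bounds \eqref{ill} for the types $k+2$ and $k^*$ are at most
\[
(8/N_k)^{1-r}(n_1\cdots n_k)^2/(1-m_{k-1}(r)).
\]
This is below $2^{-k}$ for large $n_k$.

We now find two solutions of \eqref{h}. Put $\kappa_j=\varepsilon_j/a_j$. We may assume $\kappa_1>2$ and $\kappa_{j+1}\ge2\kappa_j$. In terms of $q_j=a_{j+1}h_{j+1}/(a_jh_j)$, equation \eqref{h} reads $q_j=\kappa_j/(1+q_{j+1})$. Solve it backwards from $q_n=0$. Then
\[
\kappa_j/(1+\kappa_{j+1})\le q_j\le\kappa_j\qquad(j\le n-2),
\]
and $q_{j+2}\le1$ implies $q_{j+1}\ge\kappa_{j+1}/2$ and $q_j\le1$. Take subsequential limits along odd $n$ and along even $n$. This gives positive solutions with $q_1\le1$ and with $q_1\ge\kappa_1/2>1$. Call them $h$ and $\tilde h$; then $h_2\ne\tilde h_2$.

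Suppose the laws of $Y(h)$ and $Y(\tilde h)$ agree up to scale. By Theorem \ref{T1}, $Y(h)=cY(\tilde h)$ a.s. Let $Y^{(l)}$ be the sum of $\Pi(v)[Y]_v$ over the legally descending vertices of generation $l$. It is the limit of the part $K_n^{(l)}$ of $K_n$ that comes from their descendants.

The process $K_n^{(l)}-J_n\ge0$ vanishes at $n=l$. It obeys the same recursion as $K_n$, with illegal parts at most $\Delta_n$. Stopping it when these parts first sum to more than $\delta$ gives
\[
\Pp(Y^{(l)}-J_\infty>\varepsilon)\le\delta/\varepsilon+\Pp\Big(\sum_{n>l}\Delta_n>\delta\Big).
\]
So $Y^{(l)}\to J_\infty$ in probability, and $J_\infty(h)=cJ_\infty(\tilde h)$. Conditioning on $\F_1$ gives $J_1(h)=cJ_1(\tilde h)$. A root family of type $1$ shows that $c=1$. One of type $2$ then shows that $h_2=\tilde h_2$, a contradiction.
\end{proof}

\section{A Boutaud--Maillard problem as a particular case}

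Assume D$_\alpha$, and suppose that $R(x)\asymp x^a$ and $U(x)\asymp x^b$ as $x\to\infty$, with $a,b>0$. This is the behaviour of oscillating walks in the normal domain of attraction of a stable law of index $a+b$. Put
\[
A=\sum_ie^{-V(i)},\qquad\tilde A=\sum_ie^{-V(i)}(V(i)^+)^a .
\]
In the stable setting, Boutaud and Maillard (2020, Theorem 1) proved that $D$ is nonzero if
\begin{equation}\label{BM}
\E\big[A(\log^+A)^{a+b}+\tilde A(\log^+\tilde A)^b\big]<\infty .
\end{equation}
They conjectured that $D=0$ otherwise. Since $A\ge e^{-V(i)}$, condition \eqref{BM} forces $\E(S_1^-)^{a+b}<\infty$. This turns out to be the only obstruction.

\begin{proposition}\label{P6}
(a) If $\E(S_1^-)^{a+b}<\infty$ and $\Pp(D>0)>0$, then \eqref{BM} holds.

(b) Every random walk with $\limsup S_n=\infty$ is associated with a BRW for which $\Pp(D>0)>0$.
\end{proposition}

So the conjecture is true when $\E(S_1^-)^{a+b}<\infty$. For every walk where this moment is infinite, such as a symmetric stable walk, it fails for some BRW.

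\begin{proof}
(a) By Proposition \ref{P3}, \eqref{M} holds. From $\Gamma(y)\ge ce^{-y}\tilde A$ we get $\int\E[\tilde A;c\tilde A\ge e^y]\,U(dy)<\infty$. Hence $\E\tilde A(\log^+\tilde A)^b<\infty$.

Let $A_y$ be the part of $A$ from children with $V(i)\ge-y/2$. Then $\Gamma(y)\ge e^{-y}R(y/2)A_y$, so $\int\E[A_y;A_y>e^y]\,R(y)U(dy)<\infty$. Moreover
\[
\E[A;A>2e^y]\le2\E[A_y;A_y>e^y]+2\Pp(S_1<-y/2).
\]
Integrate this against $R\,dU$, and use $\int_{[0,x]}R\,dU\asymp x^{a+b}$.

(b) Let $q=1-\E[e^{S_1};S_1<0]>0$. With probability $q$, let the children form a Poisson process on $[0,\infty)$ with intensity $q^{-1}e^x\Pp(S_1\in dx)$. Otherwise let there be one child, whose law on $(-\infty,0)$ is proportional to $e^x\Pp(S_1\in dx)$. The off-diagonal terms of $\E\Gamma(y)^2$ sum to at most $\Psi(y)^2/q$. Together with \eqref{diag}, this gives \eqref{M}.
\end{proof}

\section{Comments and some references}

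5.1. Step 1 of the proof of Theorem \ref{T1} is the disintegration used by Biggins and Kyprianou (1997) and by Alsmeyer, Biggins and Meiners (2012). Measures on the rays appear in Alsmeyer and Mallein (2019). Step 5 is an argument of Choquet--Deny type. It is carried out along $\nu$-typical rays, so regular variation of $1-\varphi$ is not needed. Endogeny is a notion of Aldous and Bandyopadhyay (2005). The 2012 and 2019 papers also treat monotone solutions that are not LSTs, which we do not.

\noindent5.2. The change of measure is due to Lyons (1997), and its version for $D_n^+$ to Biggins and Kyprianou (2004). The sufficiency of \eqref{M} is essentially Theorem 2.1(i) of the latter paper. The link with perpetuities is Iksanov's. The block decomposition is Tanaka's (1989), and Chen (2015) used it in the finite variance case. Discarding a set of levels that the spine avoids resembles the method for perpetual integrals in Mallein and Shi (2021). The equation for $k$ in the proof of Proposition \ref{P3} goes back to Durrett and Liggett (1983). The stopping line argument for Theorem \ref{T4}(b) follows Alsmeyer and Mallein (2019).

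\noindent5.3. Theorem \ref{T5}(c) contradicts Proposition 3(c) of Iksanov (2004) for $\alpha<1$. It also contradicts Proposition 1(b) there, since regular variation of index $\alpha$ would make $Z$ live on $\cE_\alpha$, by \eqref{conv}. An error in the proof of the former statement was reported by Alsmeyer, Biggins and Meiners (2012); the example shows that the statement itself fails. Neither proposition is used here. The example also shows that the assumption $\E S_1<\infty$, which Alsmeyer and Mallein suspected could be weakened, cannot simply be removed.

\noindent5.4. For $L<\infty$ a.s., D$_\alpha$ guarantees a fixed point by Liu (1998, Theorem 1.1). Theorem \ref{T5}(a) shows that this does not extend to infinitely many summands. Two questions remain open. We have no explicit test for the existence of a fixed point when $\Pp(L=\infty)>0$ and (iii) fails. We also do not decide whether (iii) and \eqref{M} are equivalent for every walk.

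\section{Appendix}

Condition D$_\alpha$ is in force. We use the many-to-one formula: the mean of $\sum_{|v|=n}e^{-V(v)}f(\text{marks along }v)$ equals the mean of $f$ at the first $n$ marks $(X^{(j)},I_j)$.

A vertex $w$ is a \emph{ladder vertex} if $V(w)<V(u)$ for all its strict ancestors $u$; the root is one. Let $\cL_n$ be the set of admissible $w$ with $|w|\ge n$ that lie strictly below all their strict ancestors of generation at least $n$. By the definition of $R$,
\begin{equation}\label{lad}
\E\sum_{w\text{ ladder},\ V(w)\ge-x}e^{-V(w)}=R(x),\qquad\E\Big(\sum_{w\in\cL_n}e^{-V(w)}\Big|\F_n\Big)=D_n^+ .
\end{equation}

A \emph{block} is the sequence of marks $(X^{(j)},I_j)$, $j\le\sigma$, read in reverse order. Concatenate independent blocks to obtain the families along a spine $\xi$. Let the children off the spine start independent ordinary trees. This defines $\Q$. The $k$-th block ends at position $H_k$, and time $0$ counts as a block end.

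\begin{lemma}\label{L1}
(a) On the event that $n$ is a block end, the first $n$ marks have under $\Q$ the same law as they have under $\Pp$ on $\{S_k\ge0,\ k\le n\}$. In particular,
\[
U(dy)=\sum_n\Pp(S_n\in dy,\ S_k\ge0\text{ for }k\le n).
\]
(b) If $\tau$ is the first block end with $\tau\ge n$, then
\[
\E_\Q f(\text{marks up to }\tau)=\E\sum_{w\in\cL_n}e^{-V(w)}f(\text{marks along }w).
\]
(c) For $|v|=n$ and $A\in\F_n$,
\[
\Q(A,\xi_n=v)=\E[\Psi(V(v));A,\ v\text{ admissible}].
\]
The spine has mean occupation measure $R\,dU$.

\noindent(d) $\E[R(x+S_1);x+S_1\ge0]=R(x)$ for $x\ge0$.
\end{lemma}

\begin{proof}
The blocks are exactly the marked paths, of any length $n\ge1$, with $S_k>S_n\ge0$ for $0<k<n$. Reversal preserves the product law of the marks. A finite path is a concatenation of blocks if and only if it stays nonnegative. The decomposition is then unique, and its ends are the times $j$ with $S_j\le S_k$ for all later $k$. This proves (a) and (b). Part (c) follows from (b), \eqref{lad} and (a).

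The left side of (d) equals $\sum_{n\ge1}\Pp(S_n\ge-x,\ S_n<S_k\text{ for }0<k<n)$. The paths with $S_n<0$ contribute $R(x)-1$. The others are the blocks, and they contribute $1$.
\end{proof}

\begin{lemma}\label{L2}
Almost surely, only finitely many vertices lie below any given level. The limit $D$ exists, is an endogenous solution of index $\alpha$, and equals
\[
\sum_{w\ \mathrm{ladder}}e^{-V(w)}[D^+]_w .
\]
Moreover $\E D^+\in\{0,1\}$ and $\ell\le2R$.
\end{lemma}

\begin{proof}
Counting first passages below $-x$ gives $\Pp(\inf V<-x)\le e^{-x}$. Consider the vertices below level $K$ whose ancestral line stays in $[-x,\infty)$. Splitting the walk at its first minimum shows that their mean number is at most $e^KR(x)U(K+x)$. This proves the first claim. In particular, there are finitely many ladder vertices.

Group the vertices $v$ of generation $n$ by the vertex $w$ at which their ancestral line first attains its minimum. As $n\to\infty$, $R(V(v))/R(V(v)-V(w))\to1$ uniformly in $v$. This gives the formula for $D$.

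The same grouping from generation $l$ on, with Fatou's lemma, gives
\[
D^+\ge\sum_{w\in\cL_l}e^{-V(w)}[D^+]_w .
\]
By \eqref{lad} both sides have the same mean, so they are equal. Hence $\E(D^+|\F_l)=(\E D^+)D_l^+$. Letting $l\to\infty$ shows that $\E D^+\in\{0,1\}$.

The ladder vertices of the subtrees of the first generation make up $\cL_1$ together with the ladder vertices other than the root. So the case $l=1$ yields $D=\sum_ie^{-V(i)}[D]_i$.

Finally, for $x\ge0$, \eqref{lad} gives $\E(1\wedge e^{-x}D)\le\Pp(\inf V<-x)+e^{-x}R(x)$, so $\ell(x)\le2R(x)$. For $x<0$ we have $\ell(x)\le1$.
\end{proof}

\begin{lemma}\label{L3}
If (iii) holds, then $\Xi<\infty$ $\Q$-a.s. Otherwise $\Xi=\infty$ $\Q$-a.s.
\end{lemma}

\begin{proof}
This is a case of the theorem of Goldie and Maller (2000); we include the short argument. Let $B_k$ be the copy of $B$ given by the $k$-th block. It is the sum of $\Psi$ over the children born along that block, with positions measured from its start. It is finite by \eqref{psi} and Lemma \ref{L1}(d). By \eqref{psi},
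\[
\sum_{k\ge1}e^{-H_{k-1}}B_k\le\Xi\le C\sum_{k\ge1}e^{-H_{k-1}/2}B_k .
\]
Under (iii), $\sum_k\Q(\log B_k>H_{k-1}/4)\le4\E U(\log^+B)<\infty$. As $\sum_ke^{-H_k/4}<\infty$ a.s., the right side is finite.

If (iii) fails, the events $A_k=\{\log B_k\ge H_{k-1}\}$ have $\sum\Q(A_k)=\infty$. Since $H\ge0$, we have $\Q(A_k\cap A_l)\le\Q(A_k)\Q(A_{l-k})$ for $k<l$. By the Kochen--Stone lemma and the Hewitt--Savage law, infinitely many $A_k$ occur a.s. The left side is then infinite.
\end{proof}

\section*{References}
{\small\parindent0pt
A\"id\'ekon, E. (2013). Convergence in law of the minimum of a branching random walk. \emph{Ann. Probab.} 41.

Aldous, D., Bandyopadhyay, A. (2005). A survey of max-type recursive distributional equations. \emph{Ann. Appl. Probab.} 15.

Alsmeyer, G., Biggins, J. D., Meiners, M. (2012). The functional equation of the smoothing transform. \emph{Ann. Probab.} 40.

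Alsmeyer, G., Iksanov, A. (2009). A log-type moment result for perpetuities and its application to martingales in supercritical branching random walks. \emph{Electron. J. Probab.} 14.

Alsmeyer, G., Mallein, B. (2019). A simple method to find all solutions to the functional equation of the smoothing transform. arXiv:1907.04111.

Biggins, J. D., Kyprianou, A. E. (1997). Seneta--Heyde norming in the branching random walk. \emph{Ann. Probab.} 25.

Biggins, J. D., Kyprianou, A. E. (2004). Measure change in multitype branching. \emph{Adv. Appl. Probab.} 36.

Boutaud, P., Maillard, P. (2020). Seneta--Heyde norming for branching random walks with $\alpha$-stable spine. arXiv:2004.03393.

Chen, X. (2015). A necessary and sufficient condition for the nontrivial limit of the derivative martingale in a branching random walk. \emph{Adv. Appl. Probab.} 47.

Durrett, R., Liggett, T. M. (1983). Fixed points of the smoothing transformation. \emph{Z. Wahrsch. Verw. Gebiete} 64.

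Goldie, C. M., Maller, R. A. (2000). Stability of perpetuities. \emph{Ann. Probab.} 28.

He, H., Liu, J., Zhang, M. (2018). On Seneta--Heyde scaling for a stable branching random walk. \emph{Adv. Appl. Probab.} 50.

Iksanov, A. M. (2004). Elementary fixed points of the BRW smoothing transforms with infinite number of summands. \emph{Stochastic Process. Appl.} 114.

Liu, Q. (1998). Fixed points of a generalized smoothing transformation and applications to the branching random walk. \emph{Adv. Appl. Probab.} 30.

Lyons, R. (1997). A simple path to Biggins' martingale convergence for branching random walk. In \emph{Classical and Modern Branching Processes}, Springer.

Mallein, B., Shi, Q. (2021). A necessary and sufficient condition for the convergence of the derivative martingale in a branching L\'evy process. arXiv:2105.07919.

Robbins, H., Siegmund, D. (1971). A convergence theorem for non negative almost supermartingales and some applications. In \emph{Optimizing Methods in Statistics}, Academic Press.

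Tanaka, H. (1989). Time reversal of random walks in one dimension. \emph{Tokyo J. Math.} 12.
\par}
\end{document}
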